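# Exact exponential mixing and absolute continuity for diffusions discretised with discrete noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weak backward error analysis shows that a discretised diffusion mixes up to an error $O(\tau^N)$ that does not decay in time. We remove this error for consistent one-step schemes with arbitrary bounded increments, including coin flips. For a generic elliptic SDE on $\mathbb T^d$, $d\ge2$, and every small step $\tau$, the scheme has a unique invariant measure. It converges to this measure from every starting point, at an exponential rate independent of $\tau$. The measure is absolutely continuous, and its backward error expansion holds in $L^2$, with error $e^{-c/\sqrt\tau}$ for analytic data. The results also apply to hypoelliptic equations. They follow from a spectral gap theorem for random diffeomorphisms that allows arbitrary volume distortion. That theorem also shows that, on every closed connected manifold of dimension at least two, an open and dense set of random walks by diffeomorphisms equidistributes exponentially fast from every point towards an absolutely continuous measure.

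## 1. Introduction

### 1.1 The problem

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$, consider
$$dX=f(X)\,dt+\sum_{\ell=1}^m\sigma_\ell(X)\,dW^\ell \tag{1}$$
with smooth coefficients and generator $L$. The simplest weak scheme is
$$X_{n+1}=X_n+\tau f(X_n)+\sqrt\tau\,\sigma(X_n)\eta_{n+1},$$
where the $\eta_n$ are vectors of independent signs. The first question about such a scheme, as listed by Mattingly, Stuart and Tretyakov [MST], is whether it has a stationary measure to which it converges quickly.

For increments with a density, such as Gaussian ones, this is answered by minorisation [Ta, BT, MSH]. For contracting dynamics it is answered by synchronous coupling. Otherwise only approximate statements were available. In [MST] every invariant measure of the scheme is shown to be weakly close to that of (1). Debussche and Faou [DF], extending the expansion of [TT], construct densities $\mu^N$ such that
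$$\Big|\mathbb E u(X_n)-\int u\,\mu^N dx\Big|\le\big(P_N(n\tau)e^{-\lambda n\tau}+C_N\tau^N\big)\|u\|_{C^{8N+2}},$$
with $P_N$ a polynomial. They treat Gaussian increments, but their method uses only moments. Because of the term $\tau^N$, this estimate gives neither uniqueness nor convergence.

That term cannot always be removed. For $dX=dW$ with coin flips and rational $\sqrt\tau$, every orbit is finite. Regularity is also delicate. The law of $X_n$ is always atomic, and for the Ornstein–Uhlenbeck process on the line the invariant law is a Bernoulli convolution with parameter $1-\tau$. We show that a generic bracket condition removes both difficulties.

### 1.2 Results for numerical schemes

Put $h=\sqrt\tau$. A *scheme* is a recursion $X_n=G_n(X_{n-1})$ with
$$G_n(x)=x+h\,\sigma(x)\eta_n+h^2\psi(h,x,\zeta_n). \tag{2}$$
Here the $\zeta_n$ are i.i.d. bounded random vectors, $\eta_n$ consists of the first $m$ coordinates of $\zeta_n$, and $\psi$ is smooth for $h$ near $0$. We require
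$$\mathbb E\eta_n=0,\qquad \mathbb E\,\eta_n\eta_n^T=I,\qquad \mathbb E\,\psi(0,x,\zeta_n)=f(x).$$
This covers the weak Euler, Milstein, Runge–Kutta and implicit schemes with bounded increments. Write $P_\tau u=\mathbb E\,u\circ G_1$.

Let $V_0=f-\frac12\sum_\ell(D\sigma_\ell)\sigma_\ell$. Let $\mathcal I$ be the ideal generated by $\sigma_1,\dots,\sigma_m$ in the Lie algebra generated by $V_0,\sigma_1,\dots,\sigma_m$. Let $\mathfrak g_x$ be the space of traceless parts of the matrices $DV(x)$, where $V\in\mathcal I$ and $V(x)=0$. We make two assumptions.

* **(H1)** The law of the solution of (1) converges in total variation to a probability measure $\pi$, uniformly in the starting point.
* **(H2)** For every $x$ we have $\{V(x):V\in\mathcal I\}=\mathbb R^d$, and $\mathfrak g_xv=\mathfrak g_x^Tv=\mathbb R^d$ for all $v\neq0$.

Thus (H2) is Hörmander's condition for (1) together with its normalised linearisation. It implies that $\pi=\rho\,dx$ with $\rho$ smooth. We call (1) *compressible* if $\operatorname{div}(\rho\sigma_\ell)\not\equiv0$ for some $\ell$.

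**Theorem A.** *Assume (H1) and (H2), and fix a scheme. There are $\tau_0,\varepsilon,c,C>0$ such that the following hold for every $\tau\le\tau_0$ and $n\ge0$.*

*(a) The scheme has exactly one invariant probability measure $\pi_\tau$. It has a density $\rho_\tau$, and $\|\rho_\tau\|_{H^\varepsilon}\le C$.*

*(b) $\|P_\tau^nu-\pi_\tau(u)\|_{L^2}\le Ce^{-cn\tau}\|u\|_{L^2}$.*

*(c) If (1) is compressible, then for every Lipschitz $u$,*
$$\sup_{x}\big|\mathbb E_x u(X_n)-\pi_\tau(u)\big|\le Ce^{-cn\tau}\operatorname{Lip}(u).$$

*(d) There are smooth functions $r_0=\rho,r_1,r_2,\dots$, independent of $\tau$, such that for every $K$,*
$$\Big\|\rho_\tau-\sum_{k\le K}\tau^{k/2}r_k\Big\|_{L^2}\le C_K\tau^{(K+1)/2}.$$
*If the law of $G_1$ is unchanged by $h\mapsto-h$, as for the Euler scheme with symmetric increments, then $r_k=0$ for odd $k$.*

*(e) If $\sigma\sigma^T>0$ and $\sigma,\psi$ are real analytic, then for $K=\lfloor c/\sqrt\tau\rfloor$ the left side in (d) is at most $Ce^{-c/\sqrt\tau}$.*

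In particular, the stationary law of the coin-flip Euler scheme is within $O(\tau)$ of $\pi$ in total variation. Part (e) is a counterpart, for invariant measures, of the exponential estimates of deterministic backward error analysis [BG]. Nothing is assumed about the arithmetic of $\tau$ or the sign of the top Lyapunov exponent.

**Proposition 1.** *Conditions (H1), (H2) and compressibility hold in the following cases.*

*(i) The drift $f$ lies in a suitable open dense subset of $C^\infty$, and either $\sigma\sigma^T>0$, or $m=1$ and $\sigma$ is a constant vector with rationally independent entries.*

*(ii) The equation is $dX=-\nabla U\,dt+\sqrt2\,dW$, where $U$ is real analytic and is not of the form $U_1(x')+U_2(x'')$ for a nontrivial orthogonal splitting of $\mathbb R^d$.*

### 1.3 Results for random diffeomorphisms

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$ and volume one. Let $\mathcal D=\mathrm{Diff}^\infty(M)$ and put
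$$N(g)=1+\|g\|_{C^{d+1}}+\|g^{-1}\|_{C^{d+1}}.$$
Let $\mathcal P$ be the set of probability measures on $\mathcal D$ under which $N$ has all moments. We write $\mu_j\to\mu$ if the convergence is weak and each moment of $N$ stays bounded (equivalently, converges). This defines a metrisable topology. Finitely supported measures are dense, since empirical measures converge. Put $P_\mu u=\int u\circ g\,d\mu(g)$.

Let $\Sigma$ be the unit cotangent bundle, with its probability measure $dz=dx\,d\xi$. For $z=(x,\xi)\in\Sigma$ set
$$J_g=|\det Dg(x)|,\qquad R_g=|Dg(x)^{-T}\xi|,\qquad F_g=J_g^{-1}R_g^{-d},$$
$$\hat gz=\big(gx,\;Dg(x)^{-T}\xi/R_g\big).$$
Then $F_g$ is the Jacobian of $\hat g$ between the unit spheres over $x$ and $gx$. Consider the following conditions on a random map $g$ with law $\mu$.

* **(S)** The laws of $\hat gz$ and $\hat g^{-1}z$ have densities bounded uniformly in $z$.
* **(M)** There is a probability measure $\pi$ with $\sup_x\|\mu^{*n}*\delta_x-\pi\|_{TV}\to0$.
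* **(C)** With positive probability, $g_*\pi\ne\pi$.
* **(N)** For each $z$, the law of $(\hat gz,F_g(z))$ is absolutely continuous on $\Sigma\times(0,\infty)$.

**Theorem B.** *Let $\mu\in\mathcal P$ satisfy (S) and (M). Suppose that either (C) holds and $0<s_0\le d/2$, or (N) holds and $0\le s_0<d/2$. Then there are $\varepsilon,c,C>0$ and a neighbourhood $\mathcal U$ of $\mu$ with the following property. Every $\mu'\in\mathcal U$ has a stationary probability measure $\pi'$ such that, for $|s-s_0|\le\varepsilon$ and all $n$,*
$$\|\pi'\|_{H^{-s}}\le C,\qquad \|P_{\mu'}^nu-\pi'(u)\|_{H^s}\le Ce^{-cn}\|u\|_{H^s}.$$

The measure $\mu'$ may be finitely supported. The endpoints matter most: crossing $s=0$ gives a density, and crossing $s=d/2$ allows Dirac initial data.

**Corollary C.** *There is an open dense subset of $\mathcal P$ on which the stationary measure $\pi_\mu$ is unique, has a density in $H^\varepsilon$ for some $\varepsilon>0$, and satisfies*
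$$\sup_{x\in M}W_1(\mu^{*n}*\delta_x,\pi_\mu)\le Ce^{-cn}.$$
*Here $W_1$ is the Wasserstein distance, and the constants are locally uniform in $\mu$.*

**Corollary D.** *Let $d\geq 2$, and let $\Omega$ be a compact neighbourhood of the identity in $SL_{d+1}(\mathbb R)$. Every probability measure on $\Omega$ that is weakly close enough to normalised Haar measure has an absolutely continuous Furstenberg measure on $\mathbb{RP}^d$. In particular, this holds for the uniform measures on a nonempty open set of finite tuples of matrices.*

**Previous results.** DeWitt and Dolgopyat [DD] proved an essential spectral gap on $H^s$ for small $|s|$, and generic exponential mixing, for volume-preserving walks; see also [DDZ]. Brown, Lee, Obata and Ruan [BLOR] proved absolute continuity on surfaces near the volume-preserving case. Bénard and Zhang [BZ] work in all dimensions, again near the volume-preserving case. They prove equidistribution from every point with infinite orbit, and they note that their method gives no rate. The constructions of absolutely continuous Furstenberg measures in [BPS, Bo, BQ, Le] use arithmetic input or hold for almost every parameter.

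Theorem B allows arbitrary volume distortion, gives an exponential rate from every point, and uses no arithmetic. To my knowledge, Theorems A and B and both corollaries are new.

**Scope.** Theorem B concerns laws near a smoothing law, so it does not contain the results just cited. The state space is compact and the constants are not explicit. For incompressible equations we obtain no rate from a point mass.

**Method.** Composition with $g$ multiplies the $H^s$ norm of a wave packet by $J_g^{-1/2}R_g^{-s}$. We use Cauchy–Schwarz to share the square of this factor between $g$ and $g^{-1}$. Exactly when $0\le s\le d/2$, both shares can be taken of the form $J^\alpha F^\beta$ with $\alpha,\beta\in[0,1]$. Such a function has mean at most one for *every* diffeomorphism. Conditions (N) and (C) give a strict gain at the two endpoints.

Symbol calculus for random maps is used in [DD]. The gain at $s=0$ is related to Tsujii's transversality [Ts]. The idea that the absence of a common invariant measure forces regularity appears in [GKM]. The stability step is in the spirit of [KL].

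## 2. Preliminaries

Let $\Lambda=(1-\Delta)^{1/2}$, $\|u\|_s=\|\Lambda^su\|_{L^2}$ and $T_gu=u\circ g$. The $L^2$ adjoint of $T_g$ is $T_g^*=J_{g^{-1}}T_{g^{-1}}$. The chain rule, duality and interpolation give
$$\|T_g\|_{H^s\to H^s}\le CN(g)^C\qquad(|s|\le d). \tag{3}$$
By density of smooth functions, $T_g$ and $T_g^*$ are strongly continuous in $g$ on these spaces.

The functions $J_g^{\pm1}$ and $F_g^{\pm1}$ are also bounded by $CN(g)^C$. They are cocycles: for example, $F_{g'g}=(F_{g'}\circ\hat g)F_g$. Since $N(g'g)\le CN(g')^CN(g)^C$, convolution is continuous on $\mathcal P$.

If $\mu_j\to\mu$, Skorokhod's theorem gives random maps $g_j\to g$ almost surely with these laws. All powers of $N(g_j)$ are uniformly integrable. In particular $P_{\mu_j}u\to P_\mu u$ in $H^s$ for each $u\in H^s$, $|s|\le d$.

We use three standard facts about classical pseudodifferential operators.

* **(F1)** Every smooth function on $\Sigma$ is the principal symbol of an operator of order $0$. Principal symbols multiply under composition and are conjugated under adjoints. An operator of order $0$ is bounded on $L^2$, and it is compact if its principal symbol vanishes [Hö2, §18.1].
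* **(F2)** If $A$ has order $r$ and principal symbol $a$, then $T_gAT_g^{-1}$ has order $r$ and principal symbol $a(gx,Dg(x)^{-T}\xi)$. It depends continuously on $g\in\mathcal D$ in the operator norm $H^t\to H^{t-r}$ [Hö2, Theorem 18.1.17], [AS, §1].
* **(F3)** If $v_j\rightharpoonup0$ in $L^2$, then some subsequence has a *defect measure*. This is a finite positive measure $\omega$ on $\Sigma$ such that $\|Av_j\|_0^2\to\int|a|^2d\omega$ for every $A$ of order $0$ with principal symbol $a$ [Gé].

Fix $\mu\in\mathcal P$, and let $\mathbb E_n$ denote expectation over $g$ with law $\mu^{*n}$. Define
$$\Psi_n(\alpha,\beta)=\sup_{z\in\Sigma}\mathbb E_n\big[J_g^\alpha F_g^\beta(z)\big],\qquad \check\Psi_n(\alpha,\beta)=\sup_{z\in\Sigma}\mathbb E_n\big[J_{g^{-1}}^\alpha F_{g^{-1}}^\beta(z)\big].$$

## 3. A high-frequency inequality

**Lemma 2.** *Let $0\le s\le d/2$, $\theta=2s/d$ and $\alpha,\beta\in\mathbb R$. Put*
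$$\kappa_n=\big(\Psi_n(\alpha,\beta)\,\check\Psi_n(\alpha+1-\theta,\beta-\theta)\big)^{1/2}.$$
*If $\mu_j\to\mu$ and $u_j\rightharpoonup0$ in $H^s$ with $\limsup\|u_j\|_s\le1$, then $\limsup_j\|P_{\mu_j}^nu_j\|_s\le\kappa_n$.*

*Proof.* Define
$$w_g=J_g^\alpha F_g^\beta,\qquad \check w_g=J_{g^{-1}}^{\alpha+1-\theta}F_{g^{-1}}^{\beta-\theta}.$$
The cocycle identities and $R_g^{-d}=J_gF_g$ give
$$w_g\cdot(\check w_g\circ\hat g)=J_g^{\theta-1}F_g^{\theta}=J_g^{-1}R_g^{-2s}. \tag{4}$$

Take random maps $g_j\to g$ almost surely, with laws $\mu_j^{*n}$ and $\mu^{*n}$. Put
$$S_g=\Lambda^sT_g\Lambda^{-s},\qquad v_j=\Lambda^su_j,\qquad y_j=\mathbb E\,S_{g_j}v_j=\Lambda^sP_{\mu_j}^nu_j.$$
For fixed $v\in L^2$ we have $S_{g_j}^*v\to S_g^*v$ in norm. Hence $\langle y_j,v\rangle=\mathbb E\langle v_j,S_{g_j}^*v\rangle\to0$, by (3) and uniform integrability. So $y_j\rightharpoonup0$.

Pass to a subsequence along which $\|y_j\|_0$ tends to its upper limit $\lambda$, and along which $v_j$ and $y_j$ have defect measures $\omega$ and $\omega'$. These measures are deterministic. The mass of $\omega$ is at most $1$, and the mass of $\omega'$ is $\lambda^2$.

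Fix a realisation with $g_j\to g$. Choose $B,B'$ of order $0$ with principal symbols $\check w_g^{1/2}$ and $\check w_g^{-1/2}$. Since $B'B-I$ is compact, $\|v_j-B'Bv_j\|_0\to0$. The operator $U_j=J_{g_j}^{1/2}T_{g_j}$ is unitary on $L^2$, and
$$S_{g_j}B'=A_jU_j,\qquad A_j=\Lambda^s\big(T_{g_j}\Lambda^{-s}B'T_{g_j}^{-1}\big)J_{g_j}^{-1/2}.$$
By (F2), $A_j$ converges in the $L^2$ operator norm to an operator $A$ of order $0$. Its principal symbol is $R_g^{-s}(\check w_g\circ\hat g)^{-1/2}J_g^{-1/2}$, which equals $w_g^{1/2}$ by (4). Therefore
$$\langle S_{g_j}v_j,y_j\rangle=\langle U_jBv_j,A^*y_j\rangle+o(1).$$
By Cauchy–Schwarz and (F3),
$$\limsup_j|\langle S_{g_j}v_j,y_j\rangle|\le\Big(\int\check w_g\,d\omega\Big)^{1/2}\Big(\int w_g\,d\omega'\Big)^{1/2}.$$

The inner products on the left are uniformly integrable by (3), so the reverse Fatou lemma applies. Taking expectations and using Cauchy–Schwarz again,
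$$\lambda^2=\lim_j\mathbb E\langle S_{g_j}v_j,y_j\rangle\le\Big(\int\mathbb E\check w_g\,d\omega\Big)^{1/2}\Big(\int\mathbb Ew_g\,d\omega'\Big)^{1/2}\le\kappa_n\lambda.\qquad\blacksquare$$

## 4. Moments of the two Jacobians

**Lemma 3.** *Assume (S) and (M).*

*(i) For $\alpha,\beta\in[0,1]$, the sequences $\Psi_n(\alpha,\beta)$ and $\check\Psi_n(\alpha,\beta)$ are bounded.*

*(ii) Under (C), $\Psi_n(\alpha,1)\to0$ for $0<\alpha<1$.*

*(iii) Under (N), $\Psi_n(0,\beta)\to0$ for $0<\beta<1$.*

*Proof.* (i) Let $a_n(z)=\mathbb E_n[J_g^\alpha F_g^\beta(z)]$. For every $g$ we have $\int F_g(x,\xi)\,d\xi=1$ for all $x$, and $\int J_g\,dx=1$. Jensen's inequality gives
$$\|a_n\|_{L^1}\le\mathbb E_n\int J_g^\alpha dx\le1. \tag{5}$$
The cocycle identity gives $a_{n+1}(z)=\mathbb E_1[J_g^\alpha F_g^\beta(z)\,a_n(\hat gz)]$. By Cauchy–Schwarz and (S), there is $C_0\ge1$ with
$$\|a_{n+1}\|_\infty\le C_0\|a_n\|_{L^2}\le C_0\|a_n\|_\infty^{1/2}\|a_n\|_{L^1}^{1/2}. \tag{6}$$
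Since $a_0=1$, induction gives $\|a_n\|_\infty\le C_0^2$. The same argument applies to the law of $g^{-1}$. This proves (i).

The cocycle identity also gives $\Psi_{n+k}\le\Psi_n\Psi_k\le C_0^2\Psi_n$. In view of (6), for (ii) and (iii) it therefore suffices to prove $\liminf\|a_n\|_{L^1}=0$. We use (5) and Hölder's inequality, interpolating between the exponent $1/2$ and the exponent $0$ or $1$. The two claims then reduce respectively to
$$\liminf_n\ \mathbb E_n\int J_g^{1/2}dx=0,\qquad \liminf_n\ \mathbb E_n\int F_g^{1/2}dz=0. \tag{7}$$
We shall use von Neumann's theorem: if a contraction of a Hilbert space has no nonzero fixed vector, then the Cesàro means of its powers tend strongly to $0$.

(ii) The operator $Uv=\mathbb E_1[J_g^{1/2}\,v\circ g]$ is an average of unitary operators on $L^2(M)$. Suppose $Uv=v$ with $\|v\|_0=1$. By strict convexity, $J_g^{1/2}v\circ g=v$ almost surely. Then $|v|^2dx$ is invariant under almost every $g$. It is therefore stationary, and equals $\pi$ by (M). This contradicts (C). Since $\langle U^n1,1\rangle=\mathbb E_n\int J_g^{1/2}dx$, the first claim in (7) follows.

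(iii) Let $Hv=\mathbb E_1[F_g^{1/2}\,v\circ\hat g]$ on $L^2(\Sigma,d\pi\,d\xi)$. A change of variable in each fibre and stationarity of $\pi$ give
$$\mathbb E_1\|F_g^{1/2}v\circ\hat g\|^2=\|v\|^2.$$
Thus $H$ is a contraction, and $Hv=v$ forces $F_g(z)^{1/2}v(\hat gz)=v(z)$ for almost all $(z,g)$. If $v\neq0$, then for some $z$ with $v(z)\ne0$ we get
$$F_g(z)=|v(z)|^2/|v(\hat gz)|^2\quad\text{almost surely}.$$
So $(\hat gz,F_g(z))$ lies on a graph, contradicting (N). Hence the functions $a_n=H^n1=\mathbb E_nF_g^{1/2}$ satisfy $\liminf\int a_n\,d\pi\,d\xi=0$.

It remains to replace $\pi$ by volume. Let $b_n(x)=\int a_n(x,\xi)^2d\xi$. The $a_n$ are uniformly bounded by (i), so $\liminf\pi(b_n)=0$. Jensen's inequality and the same change of variable give $b_{n+k}\le P_\mu^kb_n$. By (M), $\limsup_k\|b_k\|_\infty\le\pi(b_n)$ for every $n$. So $b_k\to0$ uniformly, which gives the second claim in (7). ∎

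## 5. Proof of Theorem B and its corollaries

**Proof of Theorem B.** Let $\theta=2s_0/d$. In the case (C), take $(\alpha,\beta)=(\theta/2,1)$. In the case (N), take $(\alpha,\beta)=(0,(1+\theta)/2)$. In both cases $(\alpha+1-\theta,\beta-\theta)\in[0,1]^2$. Lemma 3 therefore gives $\kappa_n\to0$.

Let $Qu=u-\int u\,dx$. This is an orthogonal projection in every $H^s$. Markov operators fix constants, so $QP_{\mu'}Q=QP_{\mu'}$.

*Step 1: $\|QP_\mu^k\|_{H^{s_0}\to H^{s_0}}\to0$.* By (S), $P_\mu$ maps $L^2$ boundedly to $L^\infty$. Together with (M), this gives $\|QP_\mu^k\|_{L^2\to L^2}\to0$, which settles $s_0=0$.

For $s_0>0$, fix $n$ with $\kappa_n<1/2$. There is $C$ such that
$$\|P_\mu^nu\|_{s_0}\le\tfrac12\|u\|_{s_0}+C\|u\|_0.$$
Otherwise there would be unit vectors $u_j\in H^{s_0}$ with $\|u_j\|_0\to0$ and $\|P_\mu^nu_j\|_{s_0}>1/2$. They tend weakly to $0$, contradicting Lemma 2.

Apply this inequality to $u=QP_\mu^kv$. The norms $e_k=\|QP_\mu^k\|_{H^{s_0}\to H^{s_0}}$ then satisfy $e_{k+n}\le e_k/2+o(1)$. Hence $e_k\to0$.

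*Step 2: stability.* Now fix $n$ with $e_n+\kappa_n<1/2$. Let $\mu_j\to\mu$ and $\|u_j\|_{s_0}=1$. Along a subsequence $u_j\rightharpoonup u$, with $\|u\|_{s_0}\le1$ and $\limsup\|u_j-u\|_{s_0}\le1$. We have $P_{\mu_j}^nu\to P_\mu^nu$, and Lemma 2 applies to $u_j-u$. So along this subsequence
$$\limsup_j\|QP_{\mu_j}^nu_j\|_{s_0}\le e_n+\kappa_n<\tfrac12.$$
It follows that $\|QP_{\mu'}^n\|_{H^{s_0}\to H^{s_0}}\le1/2$ for all $\mu'$ in a neighbourhood $\mathcal U$ of $\mu$.

By (3), after shrinking $\mathcal U$, the operators $P_{\mu'}$ are uniformly bounded on $H^t$ for $|t|\le d$. Interpolating between $s_0$ and $\pm d$ gives $\varepsilon>0$ such that $\|QP_{\mu'}^n\|_{H^s\to H^s}\le3/4$ for $|s-s_0|\le\varepsilon$. Hence
$$\|QP_{\mu'}^k\|_{H^s\to H^s}\le Ce^{-ck}\quad\text{for all }k.$$

*Step 3: the stationary measure.* The probability measures $\nu_k(u)=\int P_{\mu'}^ku\,dx$ satisfy
$$\nu_{k+1}(u)-\nu_k(u)=\int(P_{\mu'}-I)QP_{\mu'}^ku\,dx.$$
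They therefore converge in $H^{-s}$, at rate $Ce^{-ck}$, to a stationary probability measure $\pi'$. Finally,
$$P_{\mu'}^ku-\pi'(u)=QP_{\mu'}^ku+(\nu_k-\pi')(u).\qquad\blacksquare$$

**Consequences.** We record three, for use below.

1. The measure $\pi'$ is the only stationary probability measure in $H^{-s}$. Indeed, such a measure $\nu$ satisfies $\nu(u)=\nu(P_{\mu'}^ku)\to\pi'(u)$ for smooth $u$. In particular, different choices of $s_0$ give the same $\pi'$.
2. For $s_0=0$, taking $s=-\varepsilon$ shows that $\pi'$ has a density in $H^\varepsilon$.
3. For $s_0=d/2$, take $s\in(d/2,d]$ within the allowed range. Then $H^s\subset C^0$ and all probability measures lie in $H^{-s}$, so $\pi'$ is the only stationary measure. Mollifying a Lipschitz function at scale $\delta$ gives
$$\|P_{\mu'}^ku-\pi'(u)\|_\infty\le C(\delta+\delta^{-d}e^{-ck})\operatorname{Lip}(u).$$
With $\delta=e^{-ck/(d+1)}$, this is exponential convergence in $W_1$ from every point.

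For the corollaries we use one further observation. Assume (S) and (M), so that $\pi$ has a density $\rho$. Then both (C) and (N) follow from this condition:

* **(A)** For every $z$, the law of $(\hat gz,F_g(z),J_g(z))$ is absolutely continuous on $\Sigma\times(0,\infty)^2$.

For (N) this is clear. If (C) failed, then $J_g(x)\rho(gx)=\rho(x)$ for almost all $(x,g)$. For some $x$ the pair $(gx,J_g(x))$ would then lie on a graph, contradicting (A).

The cocycles $\log F$ and $\log J$ extend the action of $\mathcal D$ on $\Sigma$ to an action on $\Sigma\times\mathbb R^2$. Suppose the 1-jets of a family of vector fields span all 1-jets at every point of $M$. Then their lifts span every tangent space of $\Sigma\times\mathbb R^2$, because $A\mapsto(A^T\xi,\operatorname{tr}A)$ maps matrices onto $\mathbb R^d\times\mathbb R$ when $d\ge2$.

**Proof of Corollary C.** Choose finitely many vector fields whose 1-jets span at every point. Let $\nu_t$ be the law at time $t$ of the driftless Stratonovich flow that they generate. By the standard theory of stochastic flows [Ku, Ch. 4], $\nu_t\in\mathcal P$, it is invariant under inversion, and $\nu_t\to\delta_{\mathrm{id}}$ in $\mathcal P$ as $t\to0$. The induced diffusions on $M$, $\Sigma$ and $\Sigma\times\mathbb R^2$ are elliptic.

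Given $\mu\in\mathcal P$, put $\mu_t=\nu_t*\mu*\nu_t$. Under $\mu_t$, the last factor applied in $g$ has law $\nu_t$, and the same is true for $g^{-1}$. Conditioning on the other factors gives (S), (A), and a positive lower bound for the density of $gx$. Doeblin's theorem then gives (M). Thus Theorem B applies near $\mu_t$ with both $s_0=0$ and $s_0=d/2$. Since $\mu_t\to\mu$, the union of all these neighbourhoods is open and dense. ∎

**Proof of Corollary D.** Projective vector fields include all affine fields of an affine chart, so their 1-jets span. Hence $g\mapsto(\hat gz,F_g(z),J_g(z))$ is a submersion on $SL_{d+1}(\mathbb R)$ for each $z$. This gives (A) for Haar measure on $\Omega$. By compactness of $\Omega$, $\Omega^{-1}$ and $\Sigma$, it also gives (S). The density of $gx$ is bounded below on a ball of fixed radius about $x$. Connectedness and Doeblin's theorem give (M). Now apply Theorem B with $s_0=0$ and $s_0=d/2$. ∎

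## 6. Proof of Theorem A(a)–(c)

Let $\phi_t$ be the stochastic flow of (1), and let $\mu$ be the law of $\phi_1$. For small $h$ each $G_n$ is a diffeomorphism. We regard $X_n=G_n\circ\dots\circ G_1$ as a random diffeomorphism. Let $\mu_\tau$ be the law of $X_{n(\tau)}$, where $n(\tau)=\lceil1/\tau\rceil$.

### 6.1 Convergence of the discrete flow

**Lemma 4.** *All moments of $N(X_n)$ are bounded uniformly for small $\tau$ and $n\tau\le2$. Moreover $\mu_\tau\to\mu$ in $\mathcal P$.*

*Proof.* Fix $x$ and $k\ge1$. Put
$$Y_n=D^kX_n(x),\qquad Z_n=1+\sum_{1\le i<k}|D^iX_n(x)|^k.$$
Differentiate (2). The increment $Y_{n+1}-Y_n$ is bounded by $Ch(|Y_n|+Z_n)$. Since $\mathbb E\eta_{n+1}=0$, its conditional mean is bounded by $Ch^2(|Y_n|+Z_n)$. For even $q$, Taylor's formula gives
$$\mathbb E|Y_{n+1}|^q\le(1+C\tau)\,\mathbb E|Y_n|^q+C\tau\,\mathbb EZ_n^q.$$
Gronwall's lemma and induction on $k$ bound all these moments, uniformly in $x$ and in $n\tau\le2$. Sobolev embedding then bounds all moments of all $C^k$ norms of $X_n$.

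By the implicit function theorem,
$$G_n^{-1}(x)=x-h\sigma(x)\eta_n+h^2\tilde\psi(h,x,\zeta_n)$$
with $\tilde\psi$ smooth. Also $X_n^{-1}$ has the law of $G_n^{-1}\circ\dots\circ G_1^{-1}$. So the same bounds hold for $X_n^{-1}$. By Arzelà–Ascoli, the laws $\mu_\tau$ are tight in $\mathcal D$.

To identify the limit, fix $x_1,\dots,x_p$. The chain $(X_n(x_i))_{i\le p}$ is a scheme of the form (2) for the $p$-point motion of (1). By Taylor's formula, its one-step weak error on smooth functions is $O(h^3)$. Telescoping along the smooth solution of the backward Kolmogorov equation gives weak error $O(h)$ at time $1$. So every limit point of $\mu_\tau$ has the finite-dimensional distributions of $\mu$, and equals $\mu$. ∎

### 6.2 The hypotheses of Theorem B

**Lemma 5.** *The law $\mu$ satisfies (S), (M) and (N). It satisfies (C) if (1) is compressible. For each $x$ and $v\ne0$, the law of $(gx,J_g(x)^{-1/d}Dg(x)v)$ under $\mu$ is absolutely continuous.*

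*Proof.* Condition (M) follows from (H1). Put $\bar Dg=J_g^{-1/d}Dg$. The group $\mathcal D$ acts on $\mathbb T^d\times(\mathbb R^d\setminus0)$ in two ways:
$$(x,v)\mapsto(gx,\bar Dg\,v),\qquad (x,\xi)\mapsto(gx,\bar Dg^{-T}\xi).$$
A vector field $V$ lifts respectively to $(V,A v)$ and $(V,-A^T\xi)$, where $A$ is the traceless part of $DV$. Lifting preserves brackets. By (H2), both lifted SDEs satisfy the parabolic Hörmander condition, so their laws at time $1$ have densities [Hö1]. This proves the last assertion. It also proves (N), because $F_g=|\bar Dg^{-T}\xi|^{-d}$.

The projected process on the compact manifold $\Sigma$ satisfies the same condition. Its transition density at time $1$ is jointly smooth, hence bounded. The map $\phi_1^{-1}$ has the law of the time-one flow with $V_0$ replaced by $-V_0$ [Ku, Ch. 4]. This replacement leaves $\mathcal I$ unchanged, so (S) holds.

Suppose (C) fails, so that $(\phi_1)_*\pi=\pi$ almost surely. For smooth $u$, the martingale
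$$t\mapsto\int(e^{(1-t)L}u)(\phi_tx)\,d\pi(x),\qquad 0\le t\le1,$$
has a deterministic terminal value. Its quadratic variation therefore vanishes. Its Itô integrands
$$\int(\sigma_\ell\cdot\nabla e^{(1-t)L}u)(\phi_tx)\,d\pi(x)$$
are continuous in $t$, so they vanish at $t=1$. Thus $\int\sigma_\ell\cdot\nabla u\,d\pi=0$ for all $u$ and $\ell$, and (1) is not compressible. ∎

Apply Theorem B with $s_0=0$. For small $\tau$, the law $\mu_\tau$ has a stationary measure $\pi_\tau$ bounded in $H^\varepsilon$, and a uniform spectral gap on $L^2$. If (C) holds, Theorem B with $s_0=d/2$ gives uniqueness and exponential convergence from every point. When (C) fails, uniqueness is proved in §6.3.

The scheme has an invariant probability measure by compactness. Any such measure is $\mu_\tau$-stationary, so it equals $\pi_\tau$. This proves (a).

For (b) and (c), write $n=k\,n(\tau)+i$ with $0\le i<n(\tau)$. Then $k\ge n\tau/2-1$ and
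$$P_\tau^nu-\pi_\tau(u)=P_\tau^i\big(P_{\mu_\tau}^ku-\pi_\tau(u)\big).$$
The operator $P_\tau^i$ is a contraction on $C^0$. It is uniformly bounded on $L^2$ by (3) and Lemma 4. This gives (b) and (c).

### 6.3 Uniqueness when (C) fails

Let $\Gamma$ be the group generated by $\operatorname{supp}\mu$. Since (C) fails, $J_g\,\rho\circ g=\rho$ for all $g\in\Gamma$. The indicator of $\{\rho=0\}$ is then $P_\mu$-invariant. It is continuous because the transition density is continuous. So $\rho>0$ everywhere, and $C^{-1}\le J_g\le C$ on $\Gamma$.

*Step 1: for small $\tau$, stationary measures of $\mu_\tau$ have no atoms.* If a stationary measure has atoms, those of maximal mass form a finite set. By stationarity, this set is invariant under $\operatorname{supp}\mu_\tau$.

Suppose such sets $E_j$ exist for some $\tau_j\to0$. Every $g\in\Gamma$ is a limit in $\mathcal D$ of maps $g_j$ with $g_jE_j=E_j$. Hence any weak limit of the uniform measures on $E_j$ is $\Gamma$-invariant, and so equals $\pi$. It follows that $|E_j|\to\infty$.

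Choose a closest pair of distinct points in $E_j$. Along a subsequence, both points tend to some $x$, and the direction between them tends to a unit vector $v$. No $g_j$ can bring this pair closer. Hence $|Dg(x)v|\ge1$ for all $g\in\Gamma$.

Consider the Borel function
$$q(y,w)=\inf_{g\in\Gamma}|\bar Dg(y)w|.$$
It is invariant under $(y,w)\mapsto(gy,\bar Dg(y)w)$ for $g\in\Gamma$, and it is homogeneous of degree one in $w$. Since $q(x,v)>0$, every level set $\{q=t\}$ with $t>0$ is nonempty. By invariance and the last assertion of Lemma 5, each of these sets has positive Lebesgue measure. This is impossible for uncountably many disjoint sets.

*Step 2: an atomless stationary measure equals $\pi_\tau$.* For an invertible matrix $A$ and a unit vector $v$, the restriction of $A^{-T}$ to $v^\perp$ has Jacobian $|Av|/|\det A|$. So the average of $|A^{-T}\xi|^{1-d}$ over unit vectors $\xi\perp v$ equals $|\det A|/|Av|$. Since $R_g^{1-d}=(J_gF_g)^{1-1/d}$, Lemma 3(iii) gives
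$$\sup_{x,\,|v|=1}\mathbb E_n|Dg(x)v|^{-1}\le C\,\Psi_n(0,1-1/d)\longrightarrow0.$$

Fix $n$ for which the left side is at most $1/4$. We claim that there is $C_1$ such that, for small $\tau$ and $g$ with law $\mu_\tau^{*n}$,
$$\mathbb E\operatorname{dist}(gx,gy)^{-1}\le\tfrac12\operatorname{dist}(x,y)^{-1}+C_1\qquad(x\ne y). \tag{8}$$
Otherwise (8) fails with $C_1=j$ for some $\tau_j\to0$ and points $x_j\neq y_j$. The left side is at most $C/\operatorname{dist}(x_j,y_j)$, so $\operatorname{dist}(x_j,y_j)\to0$. Pass to a subsequence with limit point $x$ and limit direction $v$, and realise $g_j\to g$ almost surely. The ratios
$$\operatorname{dist}(x_j,y_j)/\operatorname{dist}(g_jx_j,g_jy_j)$$
are uniformly integrable and tend to $|Dg(x)v|^{-1}$. This gives $1/4\ge1/2$, a contradiction.

Let $\nu$ be an atomless $\mu_\tau$-stationary probability measure, and let $B$ be a ball of radius $r$. For $g$ with law $\mu_\tau^{*nk}$,
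$$\nu(B)^2\le\mathbb E\,\nu(g^{-1}B)^2\le\iint\mathbb P\big(\operatorname{dist}(gx,gy)\le2r\big)\,d\nu(x)\,d\nu(y).$$
By (8) and Markov's inequality, the upper limit of the integrand as $k\to\infty$ is at most $4C_1r$ off the diagonal. The diagonal is null, so $\nu(B)\le Cr^{1/2}$. Hence
$$\iint\operatorname{dist}(x,y)^{-1/4}d\nu(x)\,d\nu(y)<\infty.$$
For $s_0=d/2-1/8$, the kernel of $\Lambda^{-2s_0}$ is $O(\operatorname{dist}^{-1/4})$. Thus $\nu\in H^{-s_0}$. Theorem B at this $s_0$ gives $\nu=\pi_\tau$ for small $\tau$. This completes the proof of (a)–(c). ∎

## 7. Proof of Theorem A(d) and (e)

By (b) and duality, $\|(P_\tau^*)^nv\|_0\le Ce^{-cn\tau}\|v\|_0$ whenever $\int v\,dx=0$. Summing the Neumann series, we obtain for every $r\in L^2$ with $\int r\,dx=1$
$$\|\rho_\tau-r\|_0\le Ch^{-2}\,\|P_\tau^*r-r\|_0. \tag{9}$$
So an approximate solution of the stationarity equation approximates the true density.

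**(d)** For smooth $u$, the function $P_\tau^*u=\mathbb E[J_{G_1^{-1}}\,u\circ G_1^{-1}]$ is smooth in $(h,x)$. Its Taylor series in $h$ is $u+\sum_{j\ge1}h^jB_ju$. Taking adjoints in the Taylor expansion of $P_\tau$ gives
$$B_ju=\sum_{1\le|\gamma|\le j}\frac{(-\partial)^\gamma}{\gamma!}(m_{\gamma,j}u), \tag{10}$$
where $m_{\gamma,j}(x)$ is the coefficient of $h^j$ in $\mathbb E(G_1(x)-x)^\gamma$. We have $B_1=0$, $B_2=L^*$ and $\int B_ju\,dx=0$.

For smooth $v$ of mean zero, define
$$(L^*)^{-1}v=-\int_0^\infty e^{tL^*}v\,dt.$$
The convergence in (H1) is exponential by the semigroup property, so the integral converges in $L^1$. The result has mean zero, solves $L^*r=v$, and is smooth by hypoellipticity. Set
$$r_0=\rho,\qquad r_k=-\sum_{j=1}^k(L^*)^{-1}B_{j+2}\,r_{k-j},\qquad r^{(K)}=\sum_{k\le K}h^kr_k. \tag{11}$$
All terms of order at most $h^{K+2}$ in $P_\tau^*r^{(K)}-r^{(K)}$ cancel. So (9) gives the estimate in (d). In the symmetric case $B_j=0$ for odd $j$, and (11) gives $r_k=0$ for odd $k$.

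**(e)** For $u$ periodic and holomorphic on the strip $|\operatorname{Im}x|_\infty<a$, put
$$[u]_a=\sup_{|y|_\infty<a}\|u(\cdot+iy)\|_0.$$
Cauchy's formula gives $[\partial^\gamma u]_{a-\delta}\le\gamma!\,\delta^{-|\gamma|}[u]_a$. Cauchy's formula in $h$ gives $|m_{\gamma,j}|\le C^j$ on a fixed strip, for $|\gamma|\le j$.

By ellipticity, $L^*$ is an isomorphism between the mean-zero subspaces of $L^2$ and $H^{-2}$. Let $L_z^*$ be $L^*$ with its coefficients translated by $z\in\mathbb C^d$. It is holomorphic in $z$, and for real $z$ it is conjugate to $L^*$ by a translation. So for some $b\in(0,1]$ it has a uniformly bounded inverse when $|\operatorname{Im}z|_\infty<2b$. We take $b$ small enough that the bounds on $m_{\gamma,j}$ also hold on this strip.

For $1\le|\gamma|\le2$, the map $z\mapsto(L_z^*)^{-1}\partial^\gamma u(\cdot+z)$ extends the real translates of $(L^*)^{-1}\partial^\gamma u$ holomorphically. Therefore
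$$[(L^*)^{-1}\partial^\gamma u]_a\le C[u]_a\qquad(a\le2b,\ 1\le|\gamma|\le2).$$
In particular $\rho=1-(L^*)^{-1}L^*1$ satisfies $[\rho]_{2b}<\infty$.

In (10), we absorb up to two derivatives with this bound and estimate the others by Cauchy's formula. This gives
$$[(L^*)^{-1}B_{j+2}u]_{a-\delta}\le(C/\delta)^j[u]_a\qquad(j\ge1,\ 0<\delta<a\le2b).$$
By (11), $r_k$ is a sum of at most $2^k$ products of these operators applied to $\rho$, one for each ordered decomposition $k=j_1+\dots+j_p$. Taking $\delta=b/k$ in each factor gives
$$[r_k]_b\le(Ck)^k\qquad(k\ge1).$$

Formula (10) also gives $\|B_ju\|_0\le C^j[u]_b$. Thus, when $[u]_b<\infty$, the Taylor series of $P_\tau^*u$ converges for small $h$. Testing against trigonometric polynomials shows that its sum is $P_\tau^*u$. Consequently, for $K\ge1$,
$$\|P_\tau^*r^{(K)}-r^{(K)}\|_0\le\sum_{k\le K}\ \sum_{j\ge K+3-k}h^{j+k}C^j[r_k]_b\le C_2h^3(C_2Kh)^K.$$
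Take $K=\lfloor c/h\rfloor$ with $c\le1/(eC_2)$, and apply (9). ∎

## 8. Proof of Proposition 1

We verify the following stronger condition.

* **(J)** For every $x$, $\{(V(x),DV(x)):V\in\mathcal I\}=\mathbb R^d\times\mathbb R^{d\times d}$.

Clearly (J) implies (H2).

In the cases listed, (J) also implies (H1). The transition density $p_t(x,y)$ is jointly continuous. By the Stroock–Varadhan support theorem, $p_1(x,\cdot)$ has full support for each $x$. When $m=1$, this is because a control can move arbitrarily fast along the dense line $\mathbb R\sigma$. Choose $y_0$ with $p_1(\cdot,y_0)\not\equiv0$. Then $p_2(x,y_0)>0$ for all $x$, and compactness gives Doeblin's condition.

Finally, (J) implies compressibility. Suppose $\operatorname{div}(\rho\sigma_\ell)=0$ for all $\ell$. Then $L^*\rho=0$ gives $\operatorname{div}(\rho V_0)=0$. So $\operatorname{div}(\rho V)=0$ for all $V\in\mathcal I$. At a point with $\rho(x)>0$, the condition $V(x)=0$ then forces $\operatorname{tr}DV(x)=0$. This contradicts (J).

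**(i)** Condition (J) is open in $f$ by compactness. For density, put $p=d+d^2$ and fix $\ell$. At a point where $\sigma_\ell\ne0$, the 1-jets of the fields
$$\operatorname{ad}_{\sigma_\ell}^{2k}V_0,\qquad1\le k\le p+d,$$
form a $p\times(p+d)$ matrix. This matrix is a surjective linear function of a finite jet of $V_0$. Indeed, in coordinates with $\sigma_\ell=\partial_1$, its entries are the distinct derivatives $\partial_1^{2k}V_0$ and $\partial_i\partial_1^{2k}V_0$.

Matrices of rank less than $p$ form finitely many submanifolds of codimension at least $d+1$. By Thom's jet transversality theorem, a residual set of fields $V_0$ avoids them at every point of $\{\sigma_\ell\ne0\}$. These open sets cover $\mathbb T^d$, and $f$ differs from $V_0$ by a fixed field. So (J) holds for a dense set of $f$.

**(ii)** The ideal $\mathcal I$ contains the constant fields and the fields $\partial^\gamma\nabla U$ for $|\gamma|\ge1$. Hence the Lie algebra
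$$\mathfrak h=\{DV(x):V\in\mathcal I,\ V(x)=0\}$$
contains all $\partial^\gamma\nabla^2U(x)$ with $|\gamma|\ge1$. By analyticity it contains $\nabla^2U(y)-\nabla^2U(x)$ for all $y$. Taking Fourier coefficients, it contains $kk^T$ for every $k\ne0$ with $\hat U(k)\ne0$.

Let $E$ be a maximal nonzero subspace such that $\mathfrak h$ contains $ee'^T$ for all $e,e'\in E$. One exists because $U$ is not constant. Suppose $E\ne\mathbb R^d$. Since $U$ does not split, some frequency has the form $k=e+n$ with $0\ne e\in E$ and $0\ne n\in E^\perp$.

The orthogonal projection $\Pi$ onto $E$ lies in $\mathfrak h$. The matrices $en^T$, $ne^T$ and $ee^T+nn^T$ are the components of $kk^T$ for the eigenvalues $1,-1,0$ of $\operatorname{ad}_\Pi$. So $en^T$, $ne^T$ and $nn^T$ lie in $\mathfrak h$. For $e'\in E$ we have
$$[e'e^T,en^T]=|e|^2e'n^T,\qquad[ne^T,ee'^T]=|e|^2ne'^T.$$
Thus $E+\mathbb Rn$ has the same property as $E$, contradicting maximality. Hence $\mathfrak h=\mathbb R^{d\times d}$ and (J) holds. ∎

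**Remark.** The case $m=1$ with coin flips uses only the two maps $x\mapsto x\pm\sqrt\tau\,\sigma+\tau f(x)$. The neighbourhoods in Theorem B are open and convolution is continuous. So there are open sets of *pairs* of diffeomorphisms of $\mathbb T^d$, arbitrarily close to the identity, for which the conclusions of Corollary C hold.
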